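\documentclass{article}
\usepackage{latexsym,amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{pf}[1][Proof]{\par\noindent{\em #1.}\ }{\hfill$\Box$\par\medskip}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\def\Ga{\Gamma}
\def\hG{\widehat{\Gamma}}
\def\hT{\widehat{T}}
\def\hpi{\widehat{\pi}_1}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\hZ{\widehat{\mathbb{Z}}}
\def\cM{\overline{\Mod}(S)}
\def\cl#1{\overline{\langle #1\rangle}}

\begin{document}

\title{Double cosets and conjugates of solvable subgroups\\ of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that double cosets and unions of conjugates of virtually solvable subgroups of a mapping class group are closed in the congruence topology. We also show that mapping class groups and braid groups are conjugacy separable.
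\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

A subset $X$ of a group $G$ is \emph{separable} if each element outside $X$ remains outside the image of $X$ in some finite quotient of $G$. A subgroup is \emph{conjugacy distinguished} if the union of its conjugates is separable, and $G$ is \emph{conjugacy separable} if all of its conjugacy classes are separable. Now let $G=\Mod(S)$ be the mapping class group of an orientable finite type surface with $\chi(S)<0$. We call $X$ \emph{congruence separable} if it is enough to use the \emph{congruence quotients}, those given by the outer action on finite characteristic quotients of $\pi_1S$.

In polycyclic groups, double cosets \cite{LW} and conjugacy classes \cite{Rem,For} are separable. Conjugacy separability is a delicate property, and it fails for ${\rm SL}(n;\Z)$ when $n\geq 3$ \cite{Stebe2}. Grossman \cite{Gr} proved that $\Mod(S)$ is residually finite. Leininger and McReynolds \cite{LM} proved that its solvable subgroups are separable, and Klukowski \cite{Kl} improved this to congruence separability. Our main theorem extends their results in two directions.

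\begin{theorem}\label{main}
Let $A,B<\Mod(S)$ be virtually solvable and let $g\in\Mod(S)$.
\begin{itemize}
\item[(a)] The double coset $AgB$ is congruence separable.
\item[(b)] If $B<A$ and $g\in A$, then the union of the $\Mod(S)$--conjugates of the coset $Bg$ is congruence separable. In particular, $A$ is conjugacy distinguished.
\end{itemize}
\end{theorem}

The theorems of Leininger--McReynolds and Klukowski are the case $B=1$ of (a). The case $B=1$, $A=\langle g\rangle$ of (b) is the following.

\begin{corollary}\label{cs}
$\Mod(S)$ is conjugacy separable. Moreover, any two non-conjugate mapping classes have non-conjugate images in some congruence quotient.
\end{corollary}

In Section \ref{app} we deduce conjugacy separability for mapping class groups that fix the boundary pointwise, and hence for the braid groups. There is also a version for subgroups. Let $\Mod'(S)$ be the kernel of the action on $H_1(S;\Z/3)$.

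\begin{theorem}\label{sub}
Let $A<\Mod(S)$ and $B<\Mod'(S)$ be virtually solvable. If the image of $B$ is conjugate into the image of $A$ in every congruence quotient of $\Mod(S)$, then $B$ is conjugate into $A$.
\end{theorem}

We do not know whether Theorem \ref{main}(a) holds for products of three or more subgroups, whether Theorem \ref{sub} holds for every finite group $B$, or whether Corollary \ref{cs} passes to all finite index subgroups.

\subsection{Earlier work}

The proof of Theorem \ref{main}(a) adapts the Johnson filtration argument of \cite{LM}. The other results also depend on a recent preprint of Xu \cite{Xu}, which proves profinite Mostow rigidity for hyperbolic $3$--manifolds (Theorem \ref{Xu} below). For pseudo-Anosov classes, Corollary \ref{cs} follows directly from that theorem, and we claim no novelty there.

Liu \cite{Liu} had shown that the mapping classes conjugate to a given one in $\Out(\hpi S)$ fall into finitely many conjugacy classes. There can be more than one, as Hempel's periodic examples \cite{Hem} show, so our proof has to keep track of orientations. Boggi \cite{Bog} proved that torsion elements are conjugacy distinguished in genus at most two.

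Our treatment of reducible classes borrows the use of profinite trees from the work of Wilton and Zalesskii on JSJ decompositions \cite{WZ2}. It borrows the homological recognition of edge and vertex groups from combinatorial anabelian geometry \cite{Moc}. Xu also recovers splittings along multi-curves, in \cite[\S9]{Xu} and \cite[\S4]{Xu2}. We prove the versions we need, in which one of the two mapping classes is only a limit of discrete ones.

\section{Definitions and background}

Throughout, $S$ is a compact connected oriented surface with $\chi(S)<0$, $\Ga=\pi_1S$, and $\Mod(S)$ is the group of isotopy classes of orientation preserving homeomorphisms. Boundary components may be rotated and permuted, so they play the role of marked points. A \emph{boundary loop} is an element of $\Ga$ freely homotopic to a component of $\partial S$ with its boundary orientation.

Hats denote profinite completions and bars denote closures. An element $g$ of a profinite group has powers $g^\lambda$ for $\lambda\in\hZ=\prod_p\Z_p$. We write $g_p$ for its $p$--part and call $g$ a \emph{$p$--element} if $g=g_p$.

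\subsection{The congruence topology}

The group $\hG$ is torsion free with trivial center, and $\Mod(S)$ embeds in the profinite group $\Out(\hG)$ \cite{Gr}. The congruence separable sets are the closed sets of the induced topology. We write $\cM$ for the closure of $\Mod(S)$, and often use one letter for an outer automorphism and a representative of it.

Let $Y$ and $Z$ be surfaces with boundary. An isomorphism $\hpi Y\to\hpi Z$ is \emph{oriented} if it induces a bijection between the conjugacy classes of boundary loops. For closed surfaces we ask instead that it preserve the intersection form on $H_1(\,\cdot\,;\hZ)$, or equivalently the fundamental class.

An open subgroup $U<\hG$ determines a finite cover $S_U$ with $H_1(U;\hZ)=H_1(S_U;\hZ)$. Each $\Phi\in\cM$ is a limit of mapping classes. Hence $\Phi$ is oriented, and
\begin{equation}\label{form}
\Phi: H_1(U;\hZ)\longrightarrow H_1(\Phi U;\hZ)\quad\text{preserves intersection forms.}
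\end{equation}

\subsection{The Johnson filtration}

Let $\gamma_j$ be the lower central series of $\Ga$, and let $N_j$ be the kernel of $\Out(\Ga)\to\Out(\Ga/\gamma_{j+1})$.

\begin{theorem}[Bass--Lubotzky; \cite{BL}]\label{BL}
We have $\bigcap_jN_j=1$, and $N_j/N_{j+1}$ is torsion free abelian for $j\geq1$.
\end{theorem}

The Johnson homomorphism identifies $N_j/N_{j+1}$ equivariantly with a subquotient of $\Hom(H_1(\Ga),H_1(\Ga)^{\otimes(j+1)})$. If $I$ is the augmentation ideal, then the ring $\Z[\Ga]/I^{j+1}$ is additively free of finite rank, and $\Ga/\gamma_{j+1}$ embeds in its group of units (Magnus, Labute \cite{Lab}).

\subsection{Solvable subgroups}

A \emph{multi-curve} $C$ is a possibly empty set of disjoint, pairwise non-isotopic, essential, non-peripheral simple closed curves. Let $S_C$ be the compact surface obtained by cutting along $C$. Its components are the \emph{pieces} of $C$. A mapping class that preserves $C$ and is trivial on $S_C$ is a product of powers of the Dehn twists $T_c$, $c\in C$.

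Declare some of the pieces to be \emph{active}. For each active piece $Z$, choose a mapping class $a_Z$ that is the identity on $\partial Z$ and outside $Z$, and is pseudo-Anosov on $Z$. The $a_Z$ and the $T_c$ form a basis of a free abelian group $D$, which we call a \emph{split group} with multi-curve $C$.

\begin{theorem}[Birman--Lubotzky--McCarthy, Ivanov; \cite{BLM,Iv}]\label{BLM}
If $A<\Mod(S)$ is virtually solvable, then $A\cap\Mod'(S)$ is contained in a split group.
\end{theorem}

Given
\[ \alpha=\prod_Z a_Z^{\lambda_Z}\prod_{c\in C}T_c^{\lambda_c}\in D\otimes\hZ, \]
let $C(\alpha)$ be the set of $c\in C$ such that either $\lambda_c\neq0$ or $c$ borders a piece $Z$ with $\lambda_Z\ne0$. For $\alpha\in D$ this is the canonical reduction system. We call $\alpha$ \emph{generic} if $C(\alpha)=C$ and $\lambda_Z\neq0$ for every active $Z$.

Any $\alpha$ becomes generic in a smaller split group once we discard the curves outside $C(\alpha)$ and the $a_Z$ with $\lambda_Z=0$. In the same way, any subgroup $H_0<D$ lies in a split group in which some $f\in H_0$ is generic. Indeed, choose $f$ so that every coordinate that is not identically zero on $H_0$ is non-zero at $f$.

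\subsection{Periodic classes}

We use the classification of cyclic actions in the following form.

\begin{theorem}[Nielsen; \cite{Nie,Edm}]\label{Nielsen}
Let $F$ be a compact connected oriented surface. If two epimorphisms $H_1(F)\to\Z/n$ agree on every boundary component, then they differ by an orientation preserving homeomorphism of $F$ that preserves each boundary component.
\end{theorem}

\section{Profinite completions}

\subsection{Malnormality and rigidity}

A family $\{K_i\}$ of subgroups is \emph{malnormal} if $K_i\cap gK_jg^{-1}\neq1$ implies $i=j$ and $g\in K_i$. The next statement collects Theorem 3.3, Lemma 4.5, Theorem D and Theorem 9.3 of \cite{WZ1}.

\begin{theorem}[Wilton--Zalesskii]\label{WZ}
\
\begin{itemize}
\item[(a)] For a multi-curve $C$, the groups $\cl{c}$, one for each component $c$ of $C\cup\partial S$, form a malnormal family in $\hG$.
\item[(b)] Let $M$ be an orientable finite volume hyperbolic $3$--manifold, possibly closed. The closures of the fundamental groups of the cusps form a malnormal family in $\hpi M$. Every closed subgroup isomorphic to $\Z_p^2$ is conjugate into one of them.
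\end{itemize}
\end{theorem}

We call the conjugates of the groups in (a) the \emph{curve subgroups} of $C$, and the conjugates of the groups in (b) \emph{cusp subgroups}.

\begin{theorem}[Xu; \cite{Xu}, as stated in {\cite[Theorem 2.9]{Xu2}}]\label{Xu}
Let $M$ and $M'$ be complete finite volume hyperbolic $3$--manifolds. Up to an inner automorphism, every isomorphism $\hpi M\to\hpi M'$ is the completion of an isomorphism $\pi_1M\to\pi_1M'$.
\end{theorem}

Together with Mostow rigidity, this shows that $\Out(\hpi M)$ is finite.

\begin{theorem}[Bridson--Conder--Reid; {\cite[Theorem 5.1]{BCR}}]\label{BCR}
For a finitely generated Fuchsian group $\Delta$, the inclusion $\Delta\to\widehat\Delta$ induces a bijection on conjugacy classes of maximal finite subgroups.
\end{theorem}

\subsection{Profinite trees}

Let $T$ be the Bass--Serre tree of a multi-curve $C$, and let $\hT$ be the inverse limit of the graphs $N\backslash T$ over finite index normal subgroups $N<\Ga$. Since $\Ga$ is subgroup separable \cite{Scott}, $\hT$ is the standard profinite tree of the splitting of $\hG$ along $C$ \cite[\S6.5]{Rib}. The \emph{vertex groups} $G_v$ are the conjugates of the groups $\overline{\pi_1Y}=\hpi Y$, where $Y$ is a piece. The \emph{edge groups} $G_e$ are the conjugates of the groups $\cl{c}$ with $c\in C$.

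The set of edges is compact. So if a subtree has an edge, then each of its vertices is an endpoint of one of its edges. We need four facts about a profinite group acting on a profinite tree \cite[\S4.1]{Rib}.
\begin{itemize}
\item[(T1)] The fixed set of a closed subgroup is empty or a subtree.
\item[(T2)] A finite group fixes a vertex.
\item[(T3)] A group that acts freely is projective.
\item[(T4)] The quotient by a group generated by its vertex stabilizers is a tree.
\end{itemize}

By Theorem \ref{WZ}(a), a non-trivial element of $\hG$ fixes at most one edge of $\hT$. By (T1), $G_e$ then fixes only $e$ and its endpoints, and the non-abelian group $G_v$ fixes only $v$. Thus edges and vertices are determined by their stabilizers, and $v$ is an endpoint of $e$ exactly when $G_e<G_v$. Also, $G_v$ is self-normalizing and has trivial centralizer in $\hG$.

\section{Double coset separability in $\Mod(S)$}

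\begin{pf}[Proof of Theorem \ref{main}(a)]
Since $AgB=A(gBg^{-1})g$, it suffices to treat products $AB$. Such a product is a finite union of two-sided translates of $(A\cap\Mod'(S))(B\cap\Mod'(S))$. By Theorem \ref{BLM}, we may therefore assume that $A$ and $B$ are finitely generated abelian subgroups of $\Mod'(S)$. Let $f\in\Mod(S)$ lie in the closure of $AB$, and for $j\geq1$ set
\[ X_j=\{(a,b)\in A\times B: ab^{-1}\in fN_j\},\qquad P_j=\{(a,b)\in A\times B: ab^{-1}\in N_j\}. \]

We first show that $X_j$ is non-empty. Let $V=\Z[\Ga]/I^{j+1}$. The preimage of $A\times B$ in $\Aut(\Ga)^2$ acts on $\End_{\Z}(V)$ by $(a,b)\cdot x=axb^{-1}$. Inner automorphisms act on $V$ through a finitely generated nilpotent group, so this action is through a polycyclic group $Q$.

For each $m$ the ring $V/mV$ is finite, so $\Aut(\Ga)$ acts on it through its action on a finite characteristic quotient of $\Ga$. Hence a representative of $f$ is congruent, modulo every $m$, to an element of the orbit $Q\cdot\mathrm{id}$. This orbit is a conjugacy class in the polycyclic group $\End_{\Z}(V)\rtimes Q$, so it is separable \cite{Rem,For} and contains the representative. As $\Ga/\gamma_{j+1}$ embeds in $V$, we get $X_j\neq\emptyset$. Thus $X_j$ is a coset of the subgroup $P_j$.

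Next we show that $P_j/P_{j+1}$ is torsion free. Suppose that $(a,b)\in P_j$ and $(a^k,b^k)\in P_{j+1}$ with $k\geq1$. Write $a=nb$ with $n\in N_j$. Then
\[ (1+b+\dots+b^{k-1})\,n=0\quad\text{in } N_j/N_{j+1}. \]
The element $b$ acts on $\Hom(H_1(\Ga),H_1(\Ga)^{\otimes(j+1)})$ by an integer matrix congruent to the identity modulo $3$. No root of unity other than $1$ is an eigenvalue of such a matrix. So $1+b+\dots+b^{k-1}$ is invertible on $(N_j/N_{j+1})\otimes\Q$, and Theorem \ref{BL} gives $n\in N_{j+1}$.

Since $A\times B$ has finite rank, the chain $P_j$ stabilizes, and hence so does the chain $X_j$. Any $(a,b)\in\bigcap_jX_j$ satisfies $ab^{-1}=f$, by Theorem \ref{BL}.
\end{pf}

Virtually solvable subgroups of $\Out(F_n)$ are finitely generated and virtually abelian \cite{BFH}, so the same proof separates their double cosets. We also record a consequence, which is essentially Klukowski's theorem.

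\begin{corollary}\label{closure}
Let $A<\Mod(S)$ be virtually solvable. Then $\overline A\cap\Mod(S)=A$ and $\overline A=\widehat A$. The preimage of $\overline A$ in $\Aut(\hG)$ is the profinite completion of the preimage of $A$ in $\Aut(\Ga)$.
\end{corollary}

\begin{pf}
Every subgroup of $A$ is closed, so every finite index subgroup of $A$ is open in $A$. This gives the first two claims. The last follows from the right exactness of profinite completion, because $\hG$ has trivial center.
\end{pf}

In particular, $\overline D=D\otimes\hZ$ for a split group $D$. If $h\in\Mod(Y)$ is pseudo-Anosov, then the preimage of $\cl{h}\cong\hZ$ in $\Aut(\hpi Y)$ is $\hpi M_h$, where $M_h$ is the mapping torus. By Thurston's theorem, $M_h$ is hyperbolic of finite volume.

\section{Multi-curves}

We say that $\Phi\in\cM$ \emph{carries} $C$ to $C'$ if it induces a bijection from the edge groups of $C$ to those of $C'$.

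For an open subgroup $U<\hG$, let $R_C(U)\subset H_1(U)$ be the span of the images of the groups $U\cap K$, where $K$ runs over the curve subgroups of $C$. The coefficients will be $\hZ$ or $\Z_p$. Equivalently, $R_C(U)$ is spanned by the components of the preimage of $C\cup\partial S$ in $S_U$.

\subsection{Cutting}

\begin{lemma}\label{cut}
Suppose that $\Phi\in\cM$ carries $C$ to $C'$. Then $\Phi$ induces
\begin{itemize}
\item a bijection $Y\mapsto Y'$ of pieces;
\item a bijection $\pi_0\partial S_C\to\pi_0\partial S_{C'}$ that is compatible with the gluings;
\item oriented isomorphisms $\Phi_Y:\hpi Y\to\hpi Y'$, well defined up to inner automorphisms.
\end{itemize}
These constructions respect composition.
\end{lemma}

\begin{pf}
We may assume $C\neq\emptyset$, and we use coefficients in $\hZ$. By Mayer--Vietoris, the orthogonal complement $R_C(U)^\perp$ is spanned by the images of the groups $U\cap G_v$. By hypothesis and (\ref{form}), $\Phi$ takes $R_C(U)^\perp$ to $R_{C'}(\Phi U)^\perp$.

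Let $H=\Phi(G_v)$ and let $N$ be an open normal subgroup of $\hG$. Let $N^*$ be the closed subgroup generated by the groups $N\cap G_w$, where $w$ runs over the vertices of the tree $\hT'$ of $C'$. We claim that $H\cap N<N^*$.

Suppose that $x\in (H\cap N)\setminus N^*$. Choose an open normal subgroup $N_1$ with $N^*<N_1<N$ and $x\notin N_1$, and put $U=\langle x\rangle N_1$. The map from $U$ to the cyclic group $U/N_1$ kills every $U\cap G_w$, so it kills $R_{C'}(U)^\perp$. But the class of $x$ lies in $R_{C'}(U)^\perp$ and is not killed. This proves the claim.

Thus $H$ acts on the tree $N^*\backslash\hT'$ through a finite group. By (T4) and (T2), $H<G_wN$ for some $w$. Letting $N$ shrink and using compactness, we find $w$ with $H<G_w$. The same holds for $\Phi^{-1}$, so $\Phi$ induces a bijection on vertex groups. The components of $\partial S_C$ correspond to conjugacy classes of pairs $(G_v,K)$, where $K<G_v$ is a curve subgroup. This gives the two bijections and the maps $\Phi_Y$.

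It remains to show that $\Phi_Y$ is oriented. It takes each boundary loop to a conjugate of the $\kappa$th power of a boundary loop, with $\kappa\in\hZ^\times$. The only relation among the boundary classes in $H_1(Y';\hZ)$ is that their sum vanishes, so $\kappa$ is the same for all boundary components of $Y$.

Choose an open characteristic subgroup $U<\hG$ such that the cover $\widetilde Y$ of $Y$ given by $F=U\cap G_v$ has positive genus. Then $\Phi$ takes the boundary loops of $\widetilde Y$ to conjugates of the $\kappa$th powers of those of the corresponding cover $\widetilde Y'$. Let $J$ be the quotient of $H_1(\widetilde Y;\hZ)$ by the boundary classes, and let $\omega\in\Lambda^2J$ be its symplectic element.

Consider the largest quotient of $F$ that is nilpotent of class two and in which the boundary loops are central. Its commutator subgroup is $\Lambda^2J$, and the surface relation says that the product of the boundary loops is $-\omega$. Hence $\Phi(\omega)=\kappa\omega'$. By (\ref{form}), the map $J\to J'$ is symplectic, so $\kappa=1$.
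\end{pf}

For $\alpha=\prod a_Z^{\lambda_Z}\prod T_c^{\lambda_c}\in\overline D$, continuity shows that the induced map $\alpha_Y$ is $(a_Y|_Y)^{\lambda_Y}$ if $Y$ is active, and is trivial otherwise.

\subsection{Invariant conjugacy classes}

\begin{lemma}\label{fixed}
Let $D$ be a split group with multi-curve $C$, and let $\alpha\in\overline D$ be a generic $p$--element. The conjugacy class of a $p$--element $x\in\hG$ is fixed by $\alpha$ if and only if $x$ lies in a curve subgroup or in a vertex group of an inactive piece.
\end{lemma}

\begin{pf}
Elements of these subgroups have conjugacy classes fixed by $D$, and hence by $\overline D$. For the converse, we may assume that $x\neq1$ and $\alpha\neq1$. Choose a representative $t$ of $\alpha$ that fixes $x$, and replace it by its $p$--part. Then $P=\cl{x,t}<\Aut(\hG)$ is isomorphic to $\Z_p^2$.

By Corollary \ref{closure}, the preimage of $\overline D$ acts continuously on $\hT$. It preserves a $\hG$--invariant orientation of the edges, whose endpoints we denote by $d_0e$ and $d_1e$. By (T3), some non-trivial $s\in P$ has a non-empty fixed subtree $F$, and $F$ is $P$--invariant.

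We claim that if $F$ has at least two edges, then all of its edges share a vertex. In this case $s\notin\hG$, so $s$ represents $\alpha^\nu$ for some non-zero $\nu\in\Z_p$. We make two observations.

\emph{(i) If $s$ fixes two edges at $v$, then $s$ acts trivially on $G_v$.}
If $v$ is inactive, then $s$ acts on $G_v$ as conjugation by an element that normalizes two distinct edge groups. This element is trivial by Theorem \ref{WZ}(a). Now suppose that $v$ lies over an active piece $Z$, and let $M_Z$ be the mapping torus of $a_Z|_Z$. Then $s|_{G_v}$ is an element of $\hpi M_Z$. The two edge groups are the intersections of $G_v$ with two distinct cusp subgroups. By Theorem \ref{WZ}(b), $s|_{G_v}$ lies in both cusp subgroups, and so it is trivial.

\emph{(ii) For no edge $e$ of $F$ does $s$ act trivially on both $G_{d_0e}$ and $G_{d_1e}$.}
Suppose it does, and write $G_e=\cl{c}$. Both endpoints are inactive, since $\nu\lambda_Z\ne0$ for active $Z$. So $\alpha^\nu$ has a representative that is trivial on $G_{d_0e}$ and is conjugation by $c^{\pm\nu\lambda_c}$ on $G_{d_1e}$. Vertex groups have trivial centralizers, so this representative is $s$, and $\nu\lambda_c=0$. This contradicts genericity.

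Let $E_i$ be the set of edges $e$ of $F$ for which $s$ acts trivially on $G_{d_ie}$. The sets $E_0$ and $E_1$ are closed, and they are disjoint by (ii). Partition the edges of $F$ into clopen sets $U_0\supset E_0$ and $U_1\supset E_1$, and put $r(e)=d_ie$ for $e\in U_i$.

By (i), if two edges of $F$ meet at $v$, then $r$ sends both to $v$. We may therefore extend $r$ to the vertices of $F$ by setting $r(v)=r(e)$ for any edge $e$ of $F$ at $v$. The extension is continuous, because the map $(e,i)\mapsto d_ie$ onto the vertex set of $F$ is a quotient map. Since $F$ is connected and $r$ takes values in a profinite space, $r$ is constant. This proves the claim.

Thus $F$ is a vertex, an edge or a star, and so $P$ fixes a vertex $v$. If $v$ is inactive, we are done. If $v$ lies over an active piece $Z$, then $P$ embeds in $\hpi M_Z$, because $\lambda_Z\neq0$. By Theorem \ref{WZ}(b), its image lies in a cusp subgroup. Hence $x$ lies in a curve subgroup.
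\end{pf}

\begin{proposition}\label{carry}
Let $f\in\Mod'(S)$ and $\Phi\in\cM$. Suppose that $\alpha=\Phi f\Phi^{-1}$ lies in the closure of a split group. Then $\Phi$ carries $C(f)$ to $C(\alpha)$.
\end{proposition}

\begin{pf}
Fix a prime $p$ and use coefficients in $\Z_p$. We have $\Phi f_p\Phi^{-1}=\alpha_p$ and $C(f_p)=C(f)$. For $\beta=f_p$ or $\alpha_p$, let $W_\beta(U)\subset H_1(U;\Z_p)$ be the span of the $p$--elements of $U$ whose $\hG$--conjugacy classes are fixed by $\beta$. Then $\Phi W_{f_p}(U)=W_{\alpha_p}(\Phi U)$.

Pass to a split group in which $\beta$ is generic. By Lemma \ref{fixed}, $W_\beta(U)$ is spanned by $R_{C(\beta)}(U)$ together with the homology of the preimages of the inactive pieces. The radical of the intersection form on a compact surface is spanned by its boundary, so
\[ W_\beta(U)\cap W_\beta(U)^\perp=R_{C(\beta)}(U). \]
By (\ref{form}), $\Phi R_{C(f)}(U)=R_{C(\alpha_p)}(\Phi U)$ for every open $U$.

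Let $K=\cl{c}$ be a curve subgroup of $C(f)$, and let $x=\Phi(c_p)$. Take an open normal subgroup $N$ that does not contain $x$, and put $U=\langle x\rangle N$. The class of $x$ lies in $R_{C(\alpha_p)}(U)$, and it generates the cyclic $p$--group $U/N$. The subgroups of $U/N$ are totally ordered, so $U\cap K'$ maps onto $U/N$ for some curve subgroup $K'$ of $C(\alpha_p)$. That is, $x\in K'N$.

By compactness, $x\in K'$ for some such $K'$. Since $\Phi(K)$ centralizes $x$, malnormality gives $\Phi(K)<K'$. The same argument applies to $\Phi^{-1}$, so $\Phi$ induces a bijection on curve subgroups. It preserves those that come from $\partial S$, and therefore it carries $C(f)$ to $C(\alpha_p)$.

It follows that $C(\alpha_p)$ does not depend on $p$. Finally, $C(\alpha)=\bigcup_pC(\alpha_p)$.
\end{pf}

\section{Pseudo-Anosov and periodic classes}

In this section $Y$ and $Z$ are compact connected oriented surfaces of negative Euler characteristic, and $\Psi:\hpi Y\to\hpi Z$ is an oriented isomorphism. Equations involving $\Psi$ hold up to inner automorphisms. An orientation preserving homeomorphism $Y\to Z$ \emph{matches} $\Psi$ if it induces the same bijection of boundary components.

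\begin{proposition}\label{pA}
Let $h\in\Mod(Y)$ and $a\in\Mod(Z)$ be pseudo-Anosov classes that preserve each boundary component.
\begin{itemize}
\item[(a)] The group $\cl{h}$ has finite index in its centralizer in $\Out(\hpi Y)$.
\item[(b)] If $\Psi h\Psi^{-1}=a^\lambda$ with $\lambda\in\hZ$, then $\lambda\in\Z$. Moreover, $\Psi=a^\mu\psi$ for some $\mu\in\hZ$ and some homeomorphism $\psi$ that matches $\Psi$.
\end{itemize}
\end{proposition}

\begin{pf}
Conjugation in $\Aut(\hpi Y)$ defines a homomorphism from the centralizer to $\Out(\hpi M_h)$ with kernel $\cl{h}$. The target is finite by Theorem \ref{Xu}, which proves (a).

For (b), note that $a$ commutes with $a^\lambda$. So (a) shows that $\lambda\hZ$ has finite index in $\hZ$, and $\lambda=ku$ with $k\geq1$ an integer and $u\in\hZ^\times$. Thus $\Psi$ extends to an isomorphism $\hpi M_h\to\hpi M_{a^k}$ that induces multiplication by $u$ on the quotients $\hZ$.

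By Theorem \ref{Xu}, this extension is a discrete isomorphism followed by an inner automorphism. The discrete isomorphism respects the fiber subgroups and also induces $u$, so $u=\pm1$. Restricting to the fibers gives $\Psi=a^\mu\psi$, where $\psi:\pi_1Y\to\pi_1Z$ is an isomorphism whose completion is oriented.

Free groups are conjugacy separable, so $\psi$ takes boundary loops to boundary loops. By the Dehn--Nielsen--Baer theorem \cite[Chapter 8]{FM}, it is induced by an orientation preserving homeomorphism. This homeomorphism matches $\Psi$, because $a$ preserves each boundary component.
\end{pf}

\begin{proposition}\label{periodic}
Let $h\in\Mod(Y)$ and $h'\in\Mod(Z)$ have finite order $n$, and suppose that $\Psi h\Psi^{-1}=h'$. Then $\psi h\psi^{-1}=h'$ for some homeomorphism $\psi$ that matches $\Psi$.
\end{proposition}

\begin{pf}
Realize $h$ and $h'$ by periodic homeomorphisms. Let $\Delta$ be the fundamental group of the orbifold $O=Y/\langle h\rangle$, and let $\theta:\Delta\to\Z/n$ send the lifts of $h$ to $1$. The group $\Delta$ has a standard presentation
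\[ \Big\langle a_l,b_l,x_i,d_j \ \Big|\ \prod[a_l,b_l]\prod x_i\prod d_j=1,\ x_i^{m_i}=1\Big\rangle, \]
in which the $d_j$ are boundary loops. We use primes for the corresponding objects for $h'$. By Corollary \ref{closure}, $\Psi$ extends to an isomorphism $\widehat\Delta\to\widehat\Delta'$ with $\theta'\Psi=\theta$.

\emph{Step 1: the branching data agree.}
Let $c=d_j^r$ generate $\langle d_j\rangle\cap\pi_1Y$. An element of $\widehat\Delta$ that normalizes $\cl{c}$ preserves the corresponding component of $\partial Y$, so it lies in $\langle d_j\rangle\hpi Y$. By malnormality, the normalizer of $\cl{c}$ is therefore $\cl{d_j}\cong\hZ$. Now $\Psi$ is oriented, it preserves the index $r$, and roots in $\hZ$ are unique. So after reindexing, $\Psi(d_j)$ is conjugate to $d_j'$.

By Theorem \ref{BCR}, after reindexing we have $m_i=m_i'$, and $\Psi(x_i)$ is conjugate to $(x_i')^{k_i}$ for some $k_i$. Comparing abelianizations shows that $O$ and $O'$ have the same genus. We claim that $k_i\equiv1\pmod{m_i}$.

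Suppose first that $\partial Y\neq\emptyset$. Then the $x_i'$ span a copy of $\bigoplus\Z/m_i$ in the abelianization of $\widehat\Delta'$. Applying $\Psi$ to the long relation gives $\sum(k_i-1)x_i'=0$, as required.

Now suppose that $Y$ is closed. A class $\xi\in H^2(\Delta;\Z)$ has a degree, namely $\frac1n\langle\xi|_{\pi_1Y},[Y]\rangle$. It also has local invariants $\xi(x_i)\in\Q/\Z$, given by restriction to $H^2(\langle x_i\rangle;\Z)=\Hom(\langle x_i\rangle,\Q/\Z)$. By the classification of orbifold line bundles \cite[\S1]{FS}, the local invariants can be prescribed freely, and with suitable signs
\[ \deg\xi\equiv\sum_i\xi(x_i)\pmod\Z. \]
Fuchsian groups are good in the sense of Serre \cite{GJZ}, so $H^2(\widehat\Delta;\hZ)=H^2(\Delta;\Z)\otimes\hZ$. The congruence therefore holds for profinite classes as well, in $(\Q\otimes\hZ)/\hZ=\Q/\Z$. Choose $\xi'$ with $\xi'(x_i')=1/m_i$ and with all other local invariants zero. Since $\Psi$ is oriented, $\Psi^*\xi'$ has the same degree as $\xi'$. Hence $k_i/m_i\equiv1/m_i$, which proves the claim.

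We conclude that $\theta(x_i)=\theta'(x_i')$ and $\theta(d_j)=\theta'(d_j')$. Let $O^\circ$ be the complement in $O$ of small discs about the cone points. Theorem \ref{Nielsen}, applied to $O^\circ$, gives a homeomorphism that conjugates $h$ to $h'$ and agrees with $\Psi$ on the set of $\langle h\rangle$--orbits of boundary components.

\emph{Step 2: matching within orbits.}
Let $z_1,\dots,z_s$ be the components of $\partial O^\circ$, and put $u_j=\theta(z_j)$. Consider the $h$--equivariant permutations of the circles over the $z_j$ that preserve each orbit. They form the group $L=\bigoplus_j\Z/(n,u_j)$, whose generator $e_j$ acts as $h$ over $z_j$. It suffices to realize all of $L$ by homeomorphisms that commute with $h$. The realized elements form a subgroup.

Choose a base point on each $z_j$ and a lift of it to $Y$. These data are classified by an element $\vartheta\in H^1(O^\circ,\{\text{base points}\};\Z/n)$. For an oriented closed curve $b$, let $b^*$ be the class given by intersection with $b$. It depends only on the homology class of $b$.

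With a suitable sign convention, the Dehn twist about $b$ adds $\theta(b)b^*$ to $\vartheta$. Adding $z_j^*$ amounts to moving the $j$th lifted base point by $h^{\pm1}$. So a product of twists that adds $\sum r_jz_j^*$ lifts to a homeomorphism that commutes with $h$ and induces $\pm\sum r_je_j$.

If $O$ has positive genus, Theorem \ref{Nielsen} provides a non-separating simple closed curve $b$ with $\theta(b)=1$. Let $b'$ be a disjoint simple closed curve homologous to $b+z_j$. Then $T_{b'}T_b^{-(1+u_j)}$ adds $(1+u_j)z_j^*$, and so it realizes $\pm e_j$.

If $O$ has genus zero, then the twist about a curve enclosing $z_j$ and $z_k$ realizes $\pm(u_j+u_k)(e_j+e_k)$. Let $p$ be a prime dividing $n$. Since $\theta$ is onto, there is $k$ with $p\nmid u_k$. In $L/pL$ we have $e_k=0$, and the elements above become $\pm u_ke_j$, which generate $L/pL$. As this holds for every such $p$, the realized elements generate $L$.
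\end{pf}

\section{Conjugacy separability in $\Mod(S)$}

Suppose that $\Phi$ carries $C$ to $C'$. By Lemma \ref{cut}, corresponding pieces have the same rank and the same number of boundary components. So there are homeomorphisms $\phi_Y:Y\to Y'$ that match the $\Phi_Y$. Any such family glues to a mapping class $\phi$. The element $\Phi\phi^{-1}$ then carries $C'$ to itself and fixes every component of $\partial S_{C'}$. The next lemma controls the twisting along the curves.

\begin{lemma}\label{twist}
Let $h$ lie in a split group with multi-curve $C$. Suppose that $\Psi\in\cM$ carries $C$ to itself and fixes every component of $\partial S_C$. If $\Psi h\Psi^{-1}=\tau h$, where $\tau=\prod_{c\in C}T_c^{\mu_c}$ and $\mu_c\in\hZ$, then $\tau=1$.
\end{lemma}

\begin{pf}
Fix $c\in C$ and an edge of $T$ with stabilizer $\langle c\rangle$ and endpoints $v$ and $w$. By Lemma \ref{cut} and malnormality, we can choose representatives of $\Psi$ and $h$ that preserve $G_v$ and $G_w$ and fix $c$. The class $\tau$ has a representative that is trivial on $G_v$ and is conjugation by $c^{\pm\mu_c}$ on $G_w$.

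The commutator $[\Psi,h]=\Psi h\Psi^{-1}h^{-1}$ also represents $\tau$ and fixes $c$. So for some $\kappa\in\hZ$, it acts as conjugation by $c^\kappa$ on $G_v$ and as conjugation by $c^{\kappa\pm\mu_c}$ on $G_w$. We show that it is trivial on $G_v$. By symmetry it is then trivial on $G_w$, and so $\mu_c=0$.

We work in the group of automorphisms of $G_v$ that fix $c$. Its inner elements are the conjugations by elements of $\cl{c}$, and they form a central copy of $\hZ$. Let $Y$ be the piece under $v$. If $h_Y$ is trivial, then $h|_{G_v}$ is central and we are done.

Otherwise $h_Y$ is pseudo-Anosov and commutes with $\Psi_Y$. By Proposition \ref{pA}(a), $\Psi_Y^k\in\cl{h_Y}$ for some $k\geq1$. So on $G_v$, the automorphism $\Psi^k$ is a profinite power of $h$ times a central element, and $[\Psi^k,h]=1$. But $[\Psi^k,h]=[\Psi,h]^k$, because $[\Psi,h]$ is central. Hence $k\kappa=0$, and so $\kappa=0$.
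\end{pf}

\begin{proposition}\label{discrete}
Let $A<\Mod'(S)$ be solvable, $f\in\Mod(S)$ and $\Phi\in\cM$. If $\Phi f\Phi^{-1}\in\overline A$, then $\Phi f\Phi^{-1}\in A$.
\end{proposition}

\begin{pf}
Put $\alpha=\Phi f\Phi^{-1}$. Since $\Mod'(S)$ is open and normal, $f\in\Mod'(S)$. Choose a split group $D$ such that $\alpha\in\overline D$ is generic. By Proposition \ref{carry}, $\Phi$ carries $C(f)$ to the multi-curve of $D$. For each piece $Y$ of $C(f)$ we have $\Phi_Yf_Y\Phi_Y^{-1}=\alpha_{Y'}$. Hence $f_Y$ is pseudo-Anosov if $Y'$ is active, and trivial otherwise.

If $Y'$ is active, Proposition \ref{pA}(b) shows that $\lambda_{Y'}\in\Z$. It also provides a matching homeomorphism $\phi_Y$ with $\phi_Yf_Y\phi_Y^{-1}=\alpha_{Y'}$. If $Y'$ is inactive, let $\phi_Y$ be any matching homeomorphism.

Glue the $\phi_Y$ to a mapping class $\phi$. Then $h=\phi f\phi^{-1}$ lies in $D$, and $\alpha=\tau h$ for a product $\tau$ of profinite powers of the twists. Lemma \ref{twist}, applied to $\Psi=\Phi\phi^{-1}$, gives $\alpha=h$. So $\alpha\in\overline A\cap\Mod(S)=A$.
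\end{pf}

\begin{proposition}\label{realize}
Let $H<\Mod(S)$ be cyclic, or an abelian subgroup of $\Mod'(S)$. Suppose that $\Phi\in\cM$ satisfies $\Phi H\Phi^{-1}<\Mod(S)$. Then there is $\phi\in\Mod(S)$ with $\phi h\phi^{-1}=\Phi h\Phi^{-1}$ for all $h\in H$.
\end{proposition}

\begin{pf}
Write $h'=\Phi h\Phi^{-1}$ and $H_0=H\cap\Mod'(S)$. Choose a split group containing $H_0$ in which some $f\in H_0$ is generic. Then $f'\in\Mod'(S)$, and by Proposition \ref{carry}, $\Phi$ carries $C=C(f)$ to $C'=C(f')$. Since $H$ is abelian, each $h$ preserves $C$ and each $h'$ preserves $C'$. The data of Lemma \ref{cut} are $H$--equivariant.

Choose one piece $Y$ from each $H$--orbit, and let $H_Y$ be its stabilizer. We claim that some homeomorphism $\phi_Y$ matching $\Phi_Y$ satisfies
\[ \phi_Yh_Y\phi_Y^{-1}=h'_{Y'}\qquad\text{for all } h\in H_Y. \]
If $f_Y$ is pseudo-Anosov, then so is $f'_{Y'}$, and Proposition \ref{pA}(b) gives $\Phi_Y=(f'_{Y'})^\mu\phi_Y$. The claim follows, because $f'_{Y'}$ commutes with each $h'_{Y'}$. If $f_Y$ is trivial, then $H_0$ acts trivially on $Y$, since $f$ is generic. So $H_Y$ acts through a finite cyclic group, and we apply Proposition \ref{periodic} to a generator.

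Define $\phi_{hY}=h'_{Y'}\phi_Yh_Y^{-1}$ on the remaining pieces, and glue to obtain a mapping class $\phi$. For $h\in H$, the classes $h'$ and $\phi h\phi^{-1}$ agree on $S_{C'}$. Hence
\[ h'=\tau(h)\,\phi h\phi^{-1}, \]
where $\tau$ is a cocycle on $H$ with values in the twist group $\Z^{C'}$. The group $H$ acts on $\Z^{C'}$ by permuting the basis, and $H_0$ acts trivially.

Lemma \ref{twist}, applied to $\Phi\phi^{-1}$ and $\phi h\phi^{-1}$, shows that $\tau$ is trivial on $H_0$. So $\tau$ descends to the finite group $H/H_0$. By Shapiro's lemma, the first cohomology of a finite group with coefficients in a permutation lattice vanishes. Thus there is a multi-twist $\sigma$ with $h'=\sigma\phi h\phi^{-1}\sigma^{-1}$ for all $h\in H$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main}(b)]
Put $A_0=A\cap\Mod'(S)$ and $B_0=B\cap\Mod'(S)$. The set $Bg$ is a finite union of cosets $B_0x$ with $x\in A$, so it suffices to treat one such coset. Let $f\in\Mod(S)$ lie in the closure of the union of the conjugates of $B_0x$. By compactness,
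\[ \Phi f\Phi^{-1}=bx\qquad\text{for some }\Phi\in\cM\text{ and } b\in\overline{B_0}. \]
Let $n=[A:A_0]$. We write the $\langle x\rangle$--module $\overline{A_0}=A_0\otimes\hZ$ additively, and put $\nu=1+x+\dots+x^{n-1}$. Then $\Phi f^n\Phi^{-1}=\nu b+x^n$ lies in $\overline{A_0}$. By Proposition \ref{discrete}, $\nu b\in A_0$.

Let $L$ be the image of $B_0$ in $A_0/(1-x)A_0$. The map $\nu$ induces a homomorphism $L\to A_0$. Its kernel is finite, since $\nu z=0$ implies $nz\in(1-x)A_0$. Because $\hZ/\Z$ is a $\Q$--vector space, the induced map $\widehat L/L\to\widehat{A_0}/A_0$ is injective. Hence the image of $b$ in $\widehat L$ lies in $L$. In other words, $b=b_1+(1-x)y$ with $b_1\in B_0$ and $y\in\overline{A_0}$.

In multiplicative notation, this says that $bx=y(b_1x)y^{-1}$. So $y^{-1}\Phi$ conjugates $f$ to $b_1x\in B_0x$. By Proposition \ref{realize}, some mapping class does the same.
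\end{pf}

\begin{pf}[Proof of Theorem \ref{sub}]
By Theorem \ref{BLM}, $B$ is abelian. By compactness, there is $\Phi\in\cM$ with $\Phi B\Phi^{-1}<\overline A$. Since $\Mod'(S)$ is open and normal, $\Phi B\Phi^{-1}$ lies in the closure of $A\cap\Mod'(S)$. Proposition \ref{discrete} gives $\Phi B\Phi^{-1}<A$, and Proposition \ref{realize} lets us replace $\Phi$ by a mapping class.
\end{pf}

\section{Appendix: surfaces with fixed boundary}\label{app}

Let $\Sigma$ be a compact connected oriented surface with non-empty boundary and finitely many marked points. Let $\Mod(\Sigma,\partial\Sigma)$ be the group of mapping classes that fix $\partial\Sigma$ pointwise and permute the marked points. When $\Sigma$ is a disc, this is a braid group.

\begin{corollary}
$\Mod(\Sigma,\partial\Sigma)$ is conjugacy separable.
\end{corollary}

\begin{pf}
The group is trivial or cyclic for a disc with at most one marked point and for an unmarked annulus, so we exclude these cases. To each boundary component $\partial_i$, attach a one-holed surface $R_i$. Choose the genera of the $R_i$ to be distinct and larger than the genus of $\Sigma$. Replace the marked points by boundary components, and call the result $S$. Then $\Mod(\Sigma,\partial\Sigma)$ embeds in $\Mod(S)$ \cite[Theorem 3.18]{FM}.

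Suppose that $f$ and $g$ are conjugate in every finite quotient of $\Mod(\Sigma,\partial\Sigma)$. We may multiply both by the same power of the central element $\prod_iT_{\partial_i}$. If the power is large, then every $\partial_i$ belongs to both canonical reduction systems. For each of the two systems, $R_i$ is then the only piece of its genus.

By Corollary \ref{cs}, $g=\phi f\phi^{-1}$ for some $\phi\in\Mod(S)$, and $\phi$ must preserve each $R_i$. So $\phi=\phi_0\phi_1$, where $\phi_0\in\Mod(\Sigma,\partial\Sigma)$ and $\phi_1$ is supported in $\bigcup_iR_i$. Since $\phi_1$ commutes with $f$, we have $g=\phi_0f\phi_0^{-1}$.
\end{pf}

\end{document}
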